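\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[theo]{Conjecture}

\begin{document}
\title{Basis type divisors applied to abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Z.~Jiang proved Caucci's conjectural bound on the basepoint freeness threshold for very general polarized abelian varieties, apart from finitely many primitive types in each dimension. He also obtained weaker bounds for abelian fourfolds and for simple abelian varieties. We give a short proof of the conjectural bound for every complex polarized abelian variety. This contains Jiang's theorems and implies the conjecture of Ito and Lozovanu on Property $(N_p)$. Instead of cutting down log canonical centers, we minimize a translation invariant function of valuations and observe that a smallest center of a minimizer is a translate of an abelian subvariety.
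\end{abstract}
\maketitle

\section{Introduction}

The syzygies of an ample line bundle on a complex abelian variety are expected to be controlled by its degrees on abelian subvarieties. The precise prediction is due to Ito \cite{Ito1} and Lozovanu \cite{Loz}. Property $(N_{-1})$ means basepoint freeness.

\begin{conj}\label{conj}
Let $(A,L)$ be a polarized abelian variety and let $p\geq -1$ be an integer. Suppose that
\begin{equation}\label{hyp}
(L^d\cdot B)>\big(d(p+2)\big)^d
\end{equation}
for every abelian subvariety $B\subseteq A$ of dimension $d\geq 1$, including $A$ itself. Then $L$ has Property $(N_p)$.
\end{conj}

\subsection{$\mathbb Q$-twisted sheaves}
Let $g=\dim A\geq 1$, let $o$ be the origin of $A$, and let $\mu_b$ be multiplication by $b\geq 1$, with kernel $A[b]$. We write $\equiv$ for numerical equivalence. Given $t\in\mathbb Q$, choose $b$ with $b^2t\in\mathbb Z$. Following \cite{JP}, one calls $\cI_o\langle tL\rangle$ IT$^0$ if $\mu_b^*\cI_o\otimes M$ has no higher cohomology for any line bundle $M\equiv b^2tL$. The choice of $b$ does not matter. When $t>0$, such an $M$ has no higher cohomology itself, so the condition says that
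\begin{equation}\label{res}
H^0(A,M)\longrightarrow H^0(A[b],M|_{A[b]})
\end{equation}
is surjective for every $M\equiv b^2tL$. The basepoint freeness threshold is
$$\beta(L):=\inf\{t\in\mathbb Q\mid \cI_o\langle tL\rangle \text{ is IT}^0\}.$$

Jiang and Pareschi \cite{JP}, for $p\leq 0$, and Caucci \cite{C}, in general, proved that $\beta(L)<\frac1{p+2}$ implies Property $(N_p)$. Caucci's conjecture (see \cite[Conjecture 1.4]{J2}) asserts that \eqref{hyp} implies $\beta(L)<\frac1{p+2}$. One is thus led to compare $\beta(L)$ with
$$n(L):=\max_B\frac{d}{\sqrt[d]{(L^d\cdot B)}},$$
where $B\subseteq A$ runs over the abelian subvarieties of all dimensions $d\geq 1$. The maximum exists because the degrees are positive integers.\footnote{The arXiv version of \cite{J2}, whose numbering we follow, prints an infimum here. The maximum is what corresponds to \eqref{hyp}. The two agree when $A$ is simple, and so in the very general case, which is the only one where the theorems of \cite{J2} refer to $n(L)$.}

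\subsection{Known results}
Ito proved both conjectures for $g\leq 3$ \cite{Ito1,Ito2}, and Jiang showed that $\beta(L)\leq 2n(L)$ in every dimension \cite{J1}. For general $(A,L)$ of a given type, Ito obtained upper bounds by specializing to products of elliptic curves \cite{Ito3}. For many types these are smaller than $n(L)$.

The main theorem of Jiang's paper \cite[Theorem 1.5]{J2} states that $\beta(L)\leq n(L)$ for a very general $(A,L)$ of a given type, with no exception for $g=4,5$ and with finitely many possible exceptional primitive types for each $g\geq 6$. Its proof rests on Helmke's inductive procedure and his bound for the multiplicity of a log canonical center \cite{Hel}. To feed the induction, it uses the integral Hodge classes of a very general abelian variety and Debarre's bound for degrees of curves, and it treats small types separately.

Jiang also proves that $\beta(L)<\frac1{p+2}$ in the following cases \cite[Theorems 1.6, 1.8 and 1.9]{J2}:
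\begin{itemize}
\item[(i)] $g=4$, $(L^4)>((2+\frac4{\sqrt3})(p+2))^4$, and \eqref{hyp} holds for $d\leq 3$;
\item[(ii)] $g=5$, $A$ is simple and $(L^5)>(8(p+2))^5$;
\item[(iii)] $g\geq 6$, $A$ is simple and $(L^g)>((2g-\alpha_g)(p+2))^g$, for an explicit constant $\alpha_g<\sqrt5$.
\end{itemize}
Here Helmke's induction is combined with subadjunction, generic vanishing, Severi inequalities and classification results for irregular surfaces.

\subsection{Main results}
We obtain all of these statements from \cite{J2} by one argument, which needs no generality assumption and has no exceptional types.

\begin{theo}\label{main}
Every complex polarized abelian variety $(A,L)$ satisfies $\beta(L)\leq n(L)$.
\end{theo}

\begin{coro}\label{cor}
Caucci's conjecture and Conjecture \ref{conj} hold in all dimensions. In particular, $\beta(L)<\frac1{p+2}$ in the cases {\rm (i)--(iii)}.
\end{coro}

As far as we know, both conjectures were open for $g\geq 4$. Theorem \ref{main} follows by induction on $g$ from the next result.

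\begin{theo}\label{center}
Let $(A,L)$ be a polarized abelian variety of dimension $g$, and let $t>g/\sqrt[g]{(L^g)}$. There is an effective $\mathbb Q$-divisor $\Delta\equiv cL$ with $c<t$ such that $(A,\Delta)$ is log canonical and one of its log canonical centers is an abelian subvariety $B\subsetneq A$, possibly $\{o\}$.
\end{theo}

Apart from textbook material, the proofs of these two theorems use only the general facts on log canonical centers recalled in Theorem \ref{AF}. We never estimate the degree or the multiplicity of a center.

Several ideas are borrowed from K-stability. Basis type divisors and the stability threshold were introduced by Fujita and Odaka \cite{FO} and developed by Blum and Jonsson \cite{BJ}. The first count in Lemma \ref{count} is the one behind K.~Fujita's volume bound \cite{Fu}. Bases adapted to two valuations come from Abban and Zhuang \cite{AZ}. Zhuang used them to show that, on a log Fano pair, two minimizing centers meet in a union of minimizing centers \cite[Section 3]{Z}, and this is the model for Lemma \ref{subgroup}. Liu, Xu and Zhuang \cite[Section 3]{LXZ} adapt a basis to an auxiliary ample divisor; this device is what turns $g+1$ into $g$ below. A minimization over bases and valuations, with a different functional, also drives OpenAI's proof of Fujita's freeness conjecture \cite{O}, whose results we do not use. Finally, the induction through abelian subvarieties is Ito's \cite[Proposition 6.6]{Ito2}.

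What we add is a version of the stability threshold that is translation invariant in each finite degree, and the observation that it produces an abelian subvariety as a center with exactly the conjectured constant.

\section{Preliminaries}

In this section $X$ is a smooth complex projective variety.

\subsection{Log canonical centers}\label{lc}
By a \emph{valuation} we mean $v=\ord_E$, where $E$ is a prime divisor on a smooth projective variety $Y$ with a birational morphism $Y\to X$. Its \emph{center} is the image of $E$, an irreducible proper closed subset of $X$. Its \emph{log discrepancy} is $a(v)=1+\ord_E(K_{Y/X})$.

Let $\Delta$ be an effective $\mathbb Q$-divisor. The pair $(X,\Delta)$ is \emph{log canonical} if $v(\Delta)\leq a(v)$ for all $v$. In this case the centers of the valuations with $v(\Delta)=a(v)$ are its \emph{log canonical centers}. The following standard results are due to Ambro and Fujino; see \cite{A} and \cite[Theorems 9.1 and 8.1]{F}.

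\begin{theo}\label{AF}
Let $(X,\Delta)$ be log canonical.
\begin{itemize}
\item[(1)] The intersection of two log canonical centers is a union of log canonical centers.
\item[(2)] Let $W$ be a union of log canonical centers, with its reduced structure, and let $M$ be a line bundle with $M-(K_X+\Delta)$ ample. Then $H^i(X,\cI_W\otimes M)=0$ for $i>0$.
\end{itemize}
\end{theo}

The log canonical threshold of a nonzero effective divisor $\Gamma$ is $\lct(\Gamma)=\min_v a(v)/v(\Gamma)$. The minimum is attained on any log resolution. Recall that $\lct$ \emph{takes only finitely many values on a linear system}. Indeed, let $T$ be a smooth irreducible locally closed subset of the system. By generic smoothness, a log resolution of the universal divisor on $X\times T$ restricts to log resolutions of the members parametrized by a dense open subset of $T$, all with the same multiplicities and discrepancies. So $\lct$ is constant there, and Noetherian induction gives the claim.

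\subsection{Basis type divisors}
Let $M$ be a line bundle on $X$ with $N=h^0(X,M)>0$. A \emph{basis type divisor} of $M$ is a divisor $\operatorname{div}(s_1)+\dots+\operatorname{div}(s_N)$, where $s_1,\dots,s_N$ is a basis of $H^0(X,M)$. We do not normalize it. For a valuation $v$, put
$$F_v^k=\{s\in H^0(X,M)\mid v(s)\geq k\},\qquad S(M,v)=\sum_{k\geq1}\dim F_v^k .$$
The sum is finite, since the $F_v^k$ decrease and have zero intersection.

\begin{lemm}\label{basis}
Every basis type divisor $D$ of $M$ satisfies $u(D)\leq S(M,u)$ for all valuations $u$. Given two valuations $v$ and $w$, one can choose $D$ so that equality holds for both $u=v$ and $u=w$.
\end{lemm}

\begin{proof}
We have $u(D)=\sum_{k\geq 1}\#\{j\mid s_j\in F_u^k\}$. This is at most $S(M,u)$, with equality when each $F_u^k$ is spanned by a part of the basis. Any two flags in a finite dimensional vector space have a common adapted basis, by the Bruhat decomposition (see also \cite[Lemma 3.1]{AZ}).
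\end{proof}

\section{Abelian subvarieties as log canonical centers}

Let $(A,L)$ be a polarized abelian variety of dimension $g$, and put $\ell=\sqrt[g]{(L^g)}$. Fix a prime divisor $H\equiv hL$, with $h\in\mathbb Q_{>0}$, that does not contain $o$. We can take a point if $g=1$, and a general member of the very ample system $|3L|$ if $g\geq 2$.

\subsection{A translation invariant threshold}
Let $m$ be a large integer. Every line bundle $M\equiv mL$ has $h^0(A,M)=N:=(m\ell)^g/g!$. Define
$$S(v):=\min_{M\equiv mL}S(M,v)\in\mathbb Z_{\geq0},\qquad
\delta:=\inf_{S(v)>0}\frac{a(v)}{S(v)}.$$
The quantities $N$, $S$ and $\delta$ depend on $m$. By definition $\delta S(v)\leq a(v)$ for every $v$, and we call $v$ a \emph{minimizer} if equality holds. Translations of $A$ permute the line bundles $M\equiv mL$, so they preserve $S$ as well as $a$. Hence \emph{every translate of a minimizer is a minimizer}.

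Let $\ord_o$ be the order of vanishing at $o$, so that $a(\ord_o)=g$.

\begin{lemm}\label{count}
We have
$$\limsup_{m\to\infty}\ \delta mN\leq\frac{g+1}{\ell}
\qquad\text{and}\qquad
\liminf_{m\to\infty}\frac{hS(\ord_H)}{mN}\geq\frac1{g+1}.$$
\end{lemm}

\begin{proof}
Let $M\equiv mL$. Vanishing to order $k$ at $o$ imposes at most $\binom{k+g-1}{g}=k^g/g!+O(k^{g-1})$ conditions on the sections of $M$. Therefore
$$\frac{S(\ord_o)}{mN}\geq\frac1m\sum_{1\leq k\leq m\ell}\Big(1-\frac1N\binom{k+g-1}{g}\Big).$$
The right side tends to $\int_0^\ell(1-(x/\ell)^g)\,dx=\frac{g\ell}{g+1}$. Since $\delta\leq g/S(\ord_o)$, the first inequality follows.

For $kh<m$, the bundle $M(-kH)\equiv(m-kh)L$ is ample, and its space of sections has dimension $(1-kh/m)^gN$. Therefore
$$\frac{hS(\ord_H)}{mN}\geq\frac hm\sum_{1\leq k<m/h}\Big(1-\frac{kh}m\Big)^g,$$
and the right side tends to $\int_0^1(1-x)^g\,dx=\frac1{g+1}$.
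\end{proof}

In particular $\delta\to0$. From now on we take $m$ so large that $\delta<1$, and we put $r=mN+2$.

\begin{lemm}\label{two}
For any two valuations $v$ and $w$ there is a divisor $\Gamma\in|rL|$ such that
\begin{itemize}
\item[(a)] $v(\Gamma)\geq S(v)$ and $w(\Gamma)\geq S(w)$;
\item[(b)] $\delta\,u(\Gamma)\leq a(u)$ for every valuation $u$, and equality can hold only if $u$ is a minimizer.
\end{itemize}
\end{lemm}

\begin{proof}
For each $M\equiv mL$, choose a basis type divisor $D_M$ for $v$ and $w$ as in Lemma \ref{basis}. Consider the ideal sheaf $\fa=\sum_M\cO_A(-D_M)$. For every valuation $u$,
\begin{equation}\label{ideal}
u(\fa)=\min_M u(D_M)\leq S(u),\quad\text{with equality for } u=v,w.
\end{equation}
Each $rL-D_M\equiv 2L$ is globally generated by Lefschetz's theorem, so $\fa\otimes L^{\otimes r}$ is globally generated. Let $\Gamma\in|rL|$ be the divisor of a general section of this sheaf. Then (a) follows from \eqref{ideal}.

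Let $\pi\colon Y\to A$ be a log resolution of $\fa$, with $\fa\cdot\cO_Y=\cO_Y(-F)$, and write $\pi^*\Gamma=F+G$. By Bertini's theorem, $G$ is smooth and has no component in common with $F+K_{Y/A}$, and $G+F+K_{Y/A}$ has simple normal crossing support. For a prime divisor $E\subset Y$, \eqref{ideal} gives $\delta\ord_E(F)\leq a(\ord_E)$. Thus all coefficients of $\delta F-K_{Y/A}+G$ are at most $1$. Since a reduced simple normal crossing divisor on $Y$ is log canonical, we get
$$\delta\,u(\fa)+u(G)\leq a(u)\qquad\text{for every } u.$$
As $u(\Gamma)=u(\fa)+u(G)$, it follows that
$$\delta\,u(\Gamma)\leq a(u)-(1-\delta)\,u(G)\leq a(u).$$
If $\delta\,u(\Gamma)=a(u)$, then $u(G)=0$, and so $a(u)=\delta\,u(\fa)\leq\delta S(u)$. Hence $u$ is a minimizer.
\end{proof}

\begin{lemm}\label{subgroup}
The number $\delta$ is positive and rational, and there is a minimizer whose center is an abelian subvariety $B\subsetneq A$.
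\end{lemm}

\begin{proof}
For any $v$ with $S(v)>0$, Lemma \ref{two} with $w=v$ gives $\Gamma\in|rL|$ such that
$$\delta\leq\lct(\Gamma)\leq a(v)/S(v).$$
Since $\lct$ takes finitely many values on $|rL|$, we have $\lct(\Gamma)=\delta$ once $a(v)/S(v)$ is close enough to $\delta$. So $\delta$ is positive and rational. By (b), a valuation computing $\lct(\Gamma)$ is then a minimizer.

Among all minimizers, choose $v$ with center $B$ of the smallest dimension. After a translation we may assume that $o\in B$. Let $x\in B$. Then $B-x$ is the center of a translate $w$ of $v$, which is again a minimizer. Apply Lemma \ref{two} to $v$ and $w$. By (b), the pair $(A,\delta\Gamma)$ is log canonical, and each of its log canonical centers is the center of a minimizer. By (a), both $B$ and $B-x$ are among these centers.

The intersection $B\cap(B-x)$ contains $o$, so by Theorem \ref{AF}(1) it contains the center of a minimizer. That center has dimension at least $\dim B$. Since $B$ and $B-x$ are irreducible, we conclude that $B-x=B$. This holds for every $x\in B$, so the irreducible closed subset $B$ is a subgroup.
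\end{proof}

\subsection{The proof of Theorem \ref{center}}
Let $v$ be a minimizer whose center $B$ is an abelian subvariety, as in Lemma \ref{subgroup}. Since $o\in B$ and $o\notin H$, we have $v(H)=0$. Apply Lemma \ref{two} to $v$ and $w=\ord_H$, and put
$$\Delta:=\delta\big(\Gamma-S(\ord_H)\,H\big).$$
This $\mathbb Q$-divisor is effective by (a). Since $\Delta\leq\delta\Gamma$, the pair $(A,\Delta)$ is log canonical by (b). Moreover
$$v(\Delta)=\delta\,v(\Gamma)\geq\delta S(v)=a(v),$$
so $B$ is a log canonical center of $(A,\Delta)$. Finally, $\Delta\equiv cL$ with
$$c=\delta mN\cdot\Big(1+\frac2{mN}-\frac{hS(\ord_H)}{mN}\Big).$$
Both factors are nonnegative, so Lemma \ref{count} gives
$$\limsup_{m\to\infty}c\leq\frac{g+1}{\ell}\cdot\frac g{g+1}=\frac g\ell<t.$$
Any sufficiently large $m$ therefore gives the required divisor. \qed

\section{Basepoint freeness thresholds}

\subsection{The proof of Theorem \ref{main}}
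We show by induction on $g$ that the restriction map \eqref{res} is surjective for every rational $t>n(L)$, every $b$ with $b^2t\in\mathbb Z$, and every line bundle $M\equiv b^2tL$. This gives $\beta(L)\leq n(L)$.

Since $t>n(L)\geq g/\sqrt[g]{(L^g)}$, Theorem \ref{center} provides $\Delta\equiv cL$ and $B\subsetneq A$. The map $\mu_b$ is finite and \'etale. Hence $(A,\mu_b^*\Delta)$ is log canonical, and every component of $W=\mu_b^{-1}(B)$ is a log canonical center of it. The class $M-(K_A+\mu_b^*\Delta)\equiv b^2(t-c)L$ is ample, so by Theorem \ref{AF}(2) the map
$$H^0(A,M)\longrightarrow H^0(W,M|_W)$$
is surjective. If $B=\{o\}$, as is always the case for $g=1$, then $W=A[b]$ and we are done.

Suppose that $\dim B>0$. As $\mu_b(B)=B$, the variety $W$ is a disjoint union of cosets $x+B$ with $x\in A[b]$, and such a coset meets $A[b]$ in $x+B[b]$. Translation by $x$ identifies $M|_{x+B}$ with a line bundle on $B$ that is numerically equivalent to $b^2tL|_B$. Since $\dim B<g$ and $n(L|_B)\leq n(L)<t$, the induction hypothesis shows that
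$$H^0(x+B,M|_{x+B})\longrightarrow H^0(x+B[b],M|_{x+B[b]})$$
is surjective. Taking the direct sum over the cosets, we see that $H^0(W,M|_W)$ surjects onto $H^0(A[b],M|_{A[b]})$. So \eqref{res} is surjective. \qed

\subsection{The proof of Corollary \ref{cor}}
Hypothesis \eqref{hyp} says exactly that $n(L)<\frac1{p+2}$. Theorem \ref{main} then gives $\beta(L)<\frac1{p+2}$, and Property $(N_p)$ follows from the criterion of \cite{JP,C} recalled in the introduction. Each of (i), (ii) and (iii) implies \eqref{hyp}, because $2+\frac4{\sqrt3}>4$, $8>5$, and $2g-\sqrt5>g$ for $g\geq6$. \qed

\end{document}
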